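\documentclass{amsart}

\begingroup
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{gen}[thm]{}
\endgroup

\numberwithin{equation}{section}

\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\N}{\mathbb{Z}_{+}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\myqed}{\ \hfill \rule{2mm}{2mm}}
\newcommand{\noi}{\smallskip \noindent}

\begin{document}

\title[Similarity problems of every finite degree]
{Polynomially dominated operators and similarity problems of every
finite degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

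\begin{abstract}
For every integer $d\geq 1$ we construct a Hilbert space operator $C$
with the following property. Any operator polynomially dominated by $C$
with bound $M$ is similar to an operator completely polynomially
dominated by $C$, and the worst similarity constant has exact order
$M^d$. Hence every positive integer is the similarity degree, and the
length, of an operator algebra. This answers G.~Pisier's question on the
existence of algebras of finite degree greater than three. Our algebras
are singly generated and semisimple, and the spectrum of $C$ is the
closed unit disc. We also compute the degree of the truncated tensor and
symmetric algebras over an arbitrary infinite dimensional Banach space.
\end{abstract}
\maketitle

\section{Introduction}

\begin{gen}{\bf Preamble.}
Neither power boundedness (Foguel \cite{foguel}) nor polynomial
boundedness (Pisier \cite{pisier:jams}) forces a Hilbert space operator
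to be similar to a contraction. The correct condition, found by Paulsen
(see \cite{paulsen:book}), involves polynomials with matrix
coefficients. All three conditions compare an operator $T$ with the
unilateral shift. C.~Badea \cite{badea} replaced the shift by an
arbitrary operator $C$. He called $T$ \emph{polynomially dominated} by
$C$ with bound $M$ if
\begin{equation}\label{eq:dom}
\|p(T)\|\leq M\|p(C)\|
\end{equation}
for all scalar polynomials $p$, and \emph{completely polynomially
dominated} if this holds for all matrix-valued ones. He showed that the
second relation survives quadratically small perturbations of the powers
of $T$, provided a weighted shift is added to $C$. (The problem on
Foguel-Hankel operators behind \cite{badea} was later solved by Ricard
\cite{ricard}.) The problem of Halmos can now be posed for each $C$.
Does polynomial dominance imply complete polynomial dominance, and with
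what bound?

A theorem of Pisier \cite{pisier:degree} gives the form of any positive
answer. If all bounded unital homomorphisms $u$ from an operator algebra
$\A$ into $\B(H)$ are completely bounded, then
$\|u\|_{cb}\leq K\|u\|^{\alpha}$ for some $K$ and $\alpha$. The best
exponent is an integer, the \emph{similarity degree} $d(\A)$. It is also
the \emph{length} of $\A$, that is, the number of diagonal factors
needed to factorize the matrices over $\A$.

Few values of this invariant have been observed. The degree is at most
$1$ in finite dimension. It is $2$ for infinite dimensional nuclear
C$^{\ast}$-algebras and for no other C$^{\ast}$-algebras
\cite{pisier:nuclear}. It is $3$ for $\B(\ell_2)$
\cite{haagerup:cyclic,pisier:degree} and for II$_1$ factors with
property $\Gamma$ \cite{christensen}, and it is infinite for the disc
algebra \cite{pisier:jams}. Pisier asked
\cite{pisier:degree,pisier:length} for an operator algebra with
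$3<d(\A)<\infty$, and whether the finite values are unbounded. To our
knowledge no such algebra was known, selfadjoint or not. A recent
preprint \cite{openai} solves Kadison's similarity problem. By a direct
sum argument, this bounds the degrees of all C$^{\ast}$-algebras by one
constant, so large values can only come from non-selfadjoint algebras.

We prove that \emph{every positive integer is a similarity degree}, and
that this already happens for the Halmos problem relative to one
operator $C$. This operator has the same spectrum as the shift, and
$\|C^k\|=O(k^a)$ for any prescribed $a>1/2$.

An upper estimate is easy to arrange in a graded algebra which stops at
level $d$. The difficulty is the lower one. Multiplying the generators
by $M$ multiplies the top level by $M^d$. Usually the norm of the
homomorphism then becomes $M^d$ as well, and nothing is learned about
the degree. We construct commuting matrices for which all homogeneous
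scalar polynomials of degree at least two are negligible, while one
matrix-valued polynomial of degree $d$ stays large. A sequence of such
systems is then placed among the powers of a single operator, in such a
way that all unwanted products are quadratically small.

The closest earlier results that we know separate classes of multipliers
defined by factorizations of different lengths, on free groups
\cite{pisier:groups} and on $\N$ \cite{pisier:mult}; see also
\cite{kalton/lemerdy}. There the factors are only tested on the elements
of a group or a semigroup, and the similarity problem has a negative
answer. We borrow the following ideas. Testing a map on conjugate
matrices is the method of \cite{pisier:jams}. Nilpotent commuting
systems built from multilinear forms go back to Varopoulos
\cite{varo:vn}, and products of scalar and diagonal matrices to Blecher
and Paulsen \cite{blecher/paulsen}. The use of square summable errors is
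close to the nearness of \cite{badea}, and to the proof that $\ell_1$
with weight $k^a$, $a>1/2$, is isomorphic to an operator algebra
\cite{varo:Q,lss}. That fact essentially contains the case $d=1$ of our
theorem.
\end{gen}

\begin{gen}{\bf Organization of the paper.}
The rest of this section lists the known results that we use. Section 2
defines the bounds of dominance, the degree and a universal norm on
polynomials. Section 3 contains the statements. In Section 4, Theorem
\ref{thm:main} is deduced from two propositions, one on commuting
matrices and one on weights. Applications are given in Section 5. The
matrices are constructed in Section 6. The weights are constructed in
Section 7, where Theorem \ref{thm:tensor} is also proved.
\end{gen}

\begin{gen}{\bf Preliminaries.}\label{prelim}
Our general references are \cite{paulsen:book} and \cite{blm}.

\noi {\bf General notation.} All spaces are complex, and $S$ is the
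unilateral shift on $\ell_2$. An operator algebra is a norm closed
subalgebra of some $\B(H)$. A linear map is applied to matrices entry by
entry, without change of notation. If $f$ is a scalar polynomial in
several variables, $\|f\|_2$ is the $\ell_2$ norm of its coefficients.

\noi {\bf Completely bounded maps.} We use the factorization theorem of
Wittstock, Paulsen and Haagerup. A completely bounded map $\varphi$,
defined on a subspace of $\B(H)$ and with values in $\B(H_1,H_2)$, has
the form $\varphi(x)=\|\varphi\|_{cb}A\sigma(x)B$. Here $\sigma$ is a
unital $\ast$-representation of $\B(H)$ and $A$, $B$ are contractions.

\noi {\bf Blecher's theorem} \cite{blecher}, \cite[Theorem 5.2.1]{blm}.
Let $\X$ be an algebra with an operator space structure. Suppose that
$\|xy\|\leq K\|x\|\,\|y\|$ for all $m$ and all $x,y\in M_m(\X)$. Then
there is a homomorphism $\rho:\X\to\B(H)$ such that
\begin{equation}\label{eq:blecher}
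K\|x\|\leq\|\rho(x)\|\leq 2K\|x\|\qquad (x\in M_m(\X),\ m\geq1).
\end{equation}
These constants come from the usual proof. The completion of $\X$ is the
image of the universal tensor operator algebra over $\X$ under the map
$x_1\otimes\cdots\otimes x_r\mapsto(2K)^{-r}x_1\cdots x_r$. This map has
cb norm at most $\sum_{r\geq1}K^{r-1}(2K)^{-r}=1/K$, and
$x\mapsto2Kx$ is a right inverse for it.

\noi {\bf Free groups.} Haagerup's inequality
\cite[Lemma 1.4]{haagerup:map} says that
$\|\lambda(f)\|\leq(d+1)\|f\|_2$ if $f$ is supported by the words of
length $d$ in the free group $\mathbb{F}_n$, $n\geq2$. Here $\lambda$ is
the regular representation. Haagerup and Thorbj{\o}rnsen \cite{ht}
proved that there are finite dimensional unitary representations
$\sigma_j$ of $\mathbb{F}_n$ with $\|\sigma_j(f)\|\to\|\lambda(f)\|$ for
every finitely supported $f$. These seminorms are dominated by the
$\ell_1$ norm, so the convergence is uniform on bounded subsets of
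finite dimensional subspaces. Hence, given $d$ and $n$, there are
unitary matrices $U_1,\ldots,U_n$ of the same finite size such that
\begin{equation}\label{eq:free}
\Big\|\sum\alpha_{i_1\ldots i_d}U_{i_1}\cdots U_{i_d}\Big\|
\leq 2(d+1)\Big(\sum|\alpha_{i_1\ldots i_d}|^2\Big)^{1/2}
\end{equation}
for all scalars $\alpha_{i_1\ldots i_d}$.

\noi {\bf The Heinz inequality} \cite{heinz,kato}. Let $A$ and $B$ be
positive semidefinite operators on finite dimensional Hilbert spaces.
Let $Y$ satisfy $\|Y\|\leq\alpha$ and $\|BY\xi\|\leq\beta\|A\xi\|$ for
all $\xi$. Then, with $A^0=I$ and $B^0=I$,
\begin{equation}\label{eq:heinz}
\|B^{\theta}Y\xi\|\leq\alpha^{1-\theta}\beta^{\theta}\|A^{\theta}\xi\|
\qquad(0\leq\theta\leq1).
\end{equation}
\end{gen}

\section{Dominance and degree}

\begin{gen}{\bf Bounds of dominance.}\label{bounds}
As in \cite{badea}, $M_{cd}(T,C)$ denotes the least $M\leq\infty$ such
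that (\ref{eq:dom}) holds for all matrix-valued polynomials. When no
bound is mentioned, complete polynomial dominance means that
$M_{cd}(T,C)\leq1$. Paulsen's similarity theorem \cite{paulsen:pams}
gives
\begin{equation}\label{eq:paulsen}
M_{cd}(T,C)=\inf\{\|L\|\,\|L^{-1}\| : M_{cd}(L^{-1}TL,C)\leq1\},
\end{equation}
and the infimum is attained when it is finite.

Let $\A(C)$ be the closed unital algebra generated by $C$. The unital
homomorphisms $u:\A(C)\to\B(H)$ with $\|u\|\leq M$ correspond, through
$T=u(C)$, to the operators polynomially dominated by $C$ with bound $M$.
Under this correspondence $\|u\|_{cb}=M_{cd}(T,C)$.
\end{gen}

\begin{dfn}
For a unital operator algebra $\A$ and $M\geq1$, let $\Phi_{\A}(M)$ be
the supremum of $\|u\|_{cb}$ over all $H$ and all unital homomorphisms
$u:\A\to\B(H)$ with $\|u\|\leq M$. The \emph{similarity degree} of $\A$
is
$$d(\A)=\inf\{\alpha\geq0 : \sup_{M\geq1}M^{-\alpha}\Phi_{\A}(M)<\infty\}.$$
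\end{dfn}

The next theorem explains the interest of this number. We need it only
for Corollary \ref{cor:length}.

\begin{thm}[Pisier \cite{pisier:degree}]\label{thm:pisier}
Let $\A\neq\C$ be a unital operator algebra. All bounded unital
homomorphisms $\A\to\B(H)$ are completely bounded if and only if $d(\A)$
is finite. In this case $d(\A)$ is the least integer $\ell$ for which
there is a constant $K$ with the following property. Every matrix $x$
over $\A$ can be written as
\begin{equation}\label{eq:length}
x=A_0D_1A_1\cdots D_{\ell}A_{\ell},\qquad
\prod_i\|A_i\|\prod_i\|D_i\|\leq K\|x\|,
\end{equation}
with scalar matrices $A_i$ and diagonal matrices $D_i$ over $\A$.
\end{thm}

\noi {\bf The universal norm.} Let $f$ be a matrix-valued polynomial in
commuting variables $\zeta=(\zeta_1,\ldots,\zeta_N)$. We put
$$\|f\|_u=\sup\|f(R)\|,$$
where $R$ runs over all $N$-tuples of commuting Hilbert space
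contractions. Taking a direct sum, we find one such tuple $Z$ with
$\|f\|_u=\|f(Z)\|$ for all $f$. The homogeneous part of degree $r$ of
$f$ is denoted by $f_r$.

\begin{lem}\label{lem:univ}
{\rm (a)} We have $\|f_r\|_u\leq\|f\|_u$, and each coefficient of $f$
has norm at most $\|f\|_u$. If $f$ is scalar, then $\|f\|_2\leq\|f\|_u$.

\noi {\rm (b)} If $\deg f\leq d$, $M\geq1$ and $R$ is a commuting tuple
with $\|R_i\|\leq M$ for all $i$, then $\|f(R)\|\leq M^d\|f\|_u$.
\end{lem}

\noindent {\bf Proof.} The operator $f_r(Z)$ is a Fourier coefficient of
the function $\lambda\mapsto f(\lambda Z)$ on the unit circle. The rest
of (a) holds because $\|f\|_u$ majorizes $f$ on the torus. For (b), the
polynomial $\lambda\mapsto\lambda^df(R/(M\lambda))$ is bounded by
$\|f\|_u$ on the unit circle, hence also at $\lambda=1/M$. \myqed

\section{Main results}

\begin{thm}\label{thm:main}
Let $d\geq1$ be an integer and let $a>1/2$. There exist a Hilbert space
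operator $C$ and constants $c,K>0$ with the following properties.

\noi {\rm (a)} The spectrum of $C$ is the closed unit disc,
$\|C^k\|\leq Kk^a$ for $k\geq1$, and $\A(C)$ is semisimple.

\noi {\rm (b)} Let $M\geq1$ and suppose that $\|T^k\|\leq M\|C^k\|$ for
all $k\geq1$. Then
$$M_{cd}(T,C)\leq KM^d .$$
Thus $T$ is similar to an operator completely polynomially dominated by
$C$, with similarity constant at most $KM^d$.

\noi {\rm (c)} For every $M\geq1$ and every integer $m\geq1$ there is an
operator $T$ which satisfies {\rm(\ref{eq:dom})} for all polynomials
with $m\times m$ matrix coefficients, and for which
$$M_{cd}(T,C)\geq cM^d .$$
\end{thm}

The hypothesis of (b) holds whenever $T$ is polynomially dominated by
$C$ with bound $M$. Together with the case $m=1$ of (c), this answers
Pisier's question.

\begin{cor}\label{cor:main}
The operator of Theorem \ref{thm:main} satisfies
$$cM^d\leq\Phi_{\A(C)}(M)\leq KM^d\qquad(M\geq1).$$
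Hence every positive integer is the similarity degree of a singly
generated semisimple operator algebra.
\end{cor}

If we allow many generators and a radical, the degree $d$ is reached by
very simple universal algebras. Let $E$ be a Banach space. Consider the
tensor algebra $\C\oplus E\oplus\cdots\oplus E^{\otimes d}$, in which
products of more than $d$ elements of $E$ are zero. For a matrix $x$
over it put $\|x\|=\sup\|u(x)\|$, where $u$ runs over the unital
homomorphisms into some $\B(H)$ which are contractive on $E$. Let
$\mathcal{T}_d(E)$ be the resulting operator algebra. Define
$\mathcal{S}_d(E)$ in the same way from the symmetric algebra of $E$.

\begin{thm}\label{thm:tensor}
For each $d\geq1$ there is $c>0$ with the following property. If $E$ is
an infinite dimensional Banach space and $\A$ is $\mathcal{T}_d(E)$ or
$\mathcal{S}_d(E)$, then
$$cM^d\leq\Phi_{\A}(M)\leq M^d\qquad(M\geq1).$$
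In particular, $d(\A)=d$.
\end{thm}

\begin{rmk}
We do not know whether the restriction $a>1/2$ is needed in Theorem
\ref{thm:main} when $d\geq2$. Nor do we know whether uniform algebras
can have arbitrarily large finite degree.
\end{rmk}

\section{A reduction of Theorem \ref{thm:main}}

From now on $d$ is fixed and $\kappa=2(d+1)(2d)^{d/2}$. The first of the
two propositions is the source of all our lower estimates.

\begin{prop}\label{prop:matrices}
For every $n\geq2$ there exist a commuting $dn$-tuple $R$ of operators
on a finite dimensional Hilbert space and a matrix-valued polynomial $Q$
in $dn$ variables with the following properties.

\noi {\rm (a)} Every product of $d+1$ of the operators $R_i$ is zero.

\noi {\rm (b)} If $g$ is a scalar homogeneous polynomial of degree
$r\geq1$, then
$$\|g(R)\|\leq\kappa\, n^{-r(r-1)/(2d)}\|g\|_2 .$$

\noi {\rm (c)} We have $\|Q(R)\|\geq1$ and $Q=A_1D_1\cdots A_dD_d$. Here
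the $A_i$ are scalar unitary matrices, and the $D_i$ are diagonal
matrices whose diagonal entries are variables. In particular, $Q$ is
homogeneous of degree $d$ and $\|Q\|_u\leq1$.
\end{prop}

The second one makes room for these systems among the powers of one
variable. Let $\I_n$ be the set of multi-indices $I\in\N^{dn}$ with
$1\leq|I|\leq d$.

\begin{prop}\label{prop:weights}
Let $a>1/2$. There exist numbers $1\leq v_k\leq w_k\leq k^a$ and
$\eps_k>0$ $(k\geq1)$ with $\sum\eps_k^2<\infty$, numbers $W_n>0$, and
additive maps $\mu_n:\N^{dn}\to\N$ $(n\geq1)$ with the following
properties.

\noi {\rm (a)} The integers $\mu_n(I)$, for $n\geq1$ and $I\in\I_n$, are
positive and pairwise distinct.

\noi {\rm (b)} We have $w_{\mu_n(I)}=W_n^{|I|}$ for $I\in\I_n$, and
$\sum_{I\in\I_n}v_{\mu_n(I)}/w_{\mu_n(I)}\leq1$.

\noi {\rm (c)} Call a pair $(k,l)$ \emph{resonant} if $k=\mu_n(I)$ and
$l=\mu_n(J)$ for some $n$ and some $I,J\in\I_n$ with $|I|+|J|\leq d$.
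Every other pair of positive integers satisfies
\begin{equation}\label{eq:nonres}
w_{k+l}\leq(\eps_k+\eps_l)v_kv_l .
\end{equation}
\end{prop}

We now deduce Theorem \ref{thm:main} from these statements. Put
$$s=\Big(\sum_k\eps_k^2\Big)^{1/2},\qquad K_0=d+2s .$$

\begin{gen}{\bf An operator space of polynomials.}\label{space}
Let $\X=z\C[z]$, and let $\Lambda$ be the set of the integers in
Proposition \ref{prop:weights}(a). Let $\Pp_n$ be the span of the
monomials $\zeta^I$, $I\in\I_n$. Define linear maps $j_n:\Pp_n\to\X$ and
$\pi_n:\X\to\Pp_n$ by
$$j_n(\zeta^I)=W_n^{-|I|}z^{\mu_n(I)},\qquad
\pi_n(z^{\mu_n(I)})=W_n^{|I|}\zeta^I\qquad(I\in\I_n),$$
and $\pi_n(z^k)=0$ for all other $k$.

A linear map $\varphi:\X\to\B(H_1,H_2)$ will be called \emph{admissible}
if
\begin{align*}
\|\varphi(z^k)\|&\leq w_k &&\text{for all }k\notin\Lambda,\\
\|\varphi(j_nf)\|&\leq\|f\|_u &&\text{for all $n$ and all matrices $f$
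over }\Pp_n .
\end{align*}
For a matrix $x$ over $\X$ we define $\|x\|$ as the supremum of
$\|\varphi(x)\|$ over all admissible $\varphi$.

Since $\|\zeta^I\|_u=1$, we have
\begin{equation}\label{eq:mono}
\|z^k\|\leq w_k\quad(k\geq1),\qquad \|j_nf\|\leq\|f\|_u .
\end{equation}
In the other direction,
\begin{equation}\label{eq:adm}
\|\varphi(z^k)\|\leq v_k\ \text{ for all }k\geq1
\quad\Longrightarrow\quad\varphi\text{ is admissible.}
\end{equation}
Indeed, the coefficients of $f$ have norm at most $\|f\|_u$, so that
$$\|\varphi(j_nf)\|\leq\|f\|_u\sum_{I\in\I_n}
v_{\mu_n(I)}/w_{\mu_n(I)}\leq\|f\|_u .$$
Thus $\|x\|$ is finite, and vanishes only for $x=0$. We have obtained an
operator space structure on $\X$. The map $x\mapsto(\pi_nx)(Z)$ is
admissible for every commuting $dn$-tuple $Z$ of contractions. Therefore
\begin{equation}\label{eq:proj}
\|\pi_nx\|_u\leq\|x\| .
\end{equation}
\end{gen}

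\begin{gen}{\bf The product is completely bounded.}\label{product}
We split the product of $\X$ into two bilinear maps,
$xy=x\circ y+x\diamond y$. Here $z^k\circ z^l$ equals $z^{k+l}$ if
$(k,l)$ is resonant, and $0$ otherwise. Both maps are extended to
matrices by the rule of matrix multiplication. With
$\tau f=f_1+\cdots+f_d$, we have
\begin{equation}\label{eq:circ}
x\circ y=\sum_nj_n\tau(\pi_nx\cdot\pi_ny),
\end{equation}
and only finitely many terms are non-zero.

\noi {\bf The resonant part.} Let $\varphi$ be admissible. By Lemma
\ref{lem:univ}(a), the map $\varphi j_n\tau$ has cb norm at most $d$ on
the polynomials in $dn$ variables with their universal norm. The
factorization theorem gives contractions $A_n$, $B_n$ and a commuting
tuple $Z_n$ of contractions such that
$\varphi(j_n\tau f)=d\,A_nf(Z_n)B_n$.

Let $\alpha(x)$ be the row with entries $A_n\,(\pi_nx)(Z_n)$, $n\geq1$.
Let $\beta(y)$ be the column with entries $(\pi_ny)(Z_n)\,B_n$. Both
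maps vanish on $z^k$ for $k\notin\Lambda$, and on $j_nf$ only their
$n$th entry survives. Hence they are admissible. By (\ref{eq:circ}),
$\varphi(x\circ y)=d\,\alpha(x)\beta(y)$. It follows that
\begin{equation}\label{eq:res}
\|x\circ y\|\leq d\,\|x\|\,\|y\| .
\end{equation}

\noi {\bf The other part.} Let $\varphi$ be any linear map with
$\|\varphi(z^k)\|\leq w_k$ for all $k\geq1$. We do not assume that it is
admissible. We claim that
\begin{equation}\label{eq:quad}
\|\varphi(x\diamond y)\|\leq2s\,\|x\|\,\|y\| .
\end{equation}
By (\ref{eq:nonres}), there are contractions $Y_{kl}$ such that
$$\varphi(z^k\diamond z^l)=v_kv_l\,\eps_kY_{kl}+v_kv_l\,\eps_lY_{kl}.$$
Let $\alpha(z^k)$ be the row having $v_kI$ in position $k$ and zeros
elsewhere. Let $\beta(z^l)$ be the column $(v_l\eps_iY_{il})_{i\geq1}$.
The first term above is $\alpha(z^k)\beta(z^l)$, and the maps $\alpha$
and $\beta/s$ are admissible by (\ref{eq:adm}). The second term is the
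product of the row $(v_k\eps_iY_{ki})_{i\geq1}$ and the column having
$v_lI$ in position $l$. So each term contributes at most
$s\|x\|\,\|y\|$, which proves (\ref{eq:quad}).

By (\ref{eq:mono}), the estimate (\ref{eq:quad}) applies to all
admissible maps. With (\ref{eq:res}) we obtain
\begin{equation}\label{eq:mult}
\|xy\|\leq K_0\|x\|\,\|y\|
\end{equation}
for matrices $x,y$ over $\X$ of any size.
\end{gen}

\begin{gen}{\bf The operator $C$, and proof of (a).}
Let $\rho$ be given by Blecher's theorem, and set $C=\rho(z)\oplus S$.
Since $v_k\geq1$, the map $x\mapsto x(S)$ is admissible. Hence
\begin{equation}\label{eq:C}
K_0\|x\|\leq\|x(C)\|\leq2K_0\|x\|
\end{equation}
for all matrices $x$ over $\X$. Write an arbitrary matrix-valued
polynomial as $p=p(0)+x$. From $\|p(0)\|\leq\|p(S)\|$ and (\ref{eq:C})
we get
\begin{equation}\label{eq:split}
\|p(0)\|\leq\|p(C)\|,\qquad K_0\|x\|\leq2\|p(C)\| .
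\end{equation}

We have $\|C^k\|\leq2K_0w_k\leq2K_0k^a$, so the spectral radius of $C$
is at most one. As $S$ is a direct summand, the spectrum is the closed
unit disc. For scalar $x=\sum\widehat{x}(k)z^k$ we have
$$\|x\|=\sum_n\|\pi_nx\|_u+\sum_{k\notin\Lambda}w_k|\widehat{x}(k)| .$$
Here one inequality is the triangle inequality. For the other, choose a
norming functional for each term; their sum is an admissible map. So the
completion of $\X$ is an $\ell_1$-sum of finite dimensional spaces
spanned by monomials. An element of $\A(C)$ is therefore determined by
its coefficients. These are the Taylor coefficients of its Gelfand
transform on the disc, and thus $\A(C)$ is semisimple.
\end{gen}

\begin{gen}{\bf Proof of (b).}
Put $M_1=2K_0M$, so that $\|T^k\|\leq M_1w_k$ for all $k$. Let $e_i$ be
the unit multi-indices. For a matrix $f$ over $\Pp_n$, the operator
$(j_nf)(T)$ is the value of $f$ at the commuting tuple
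$(W_n^{-1}T^{\mu_n(e_i)})_{i}$. The members of this tuple have norm at
most $M_1$. By Lemma \ref{lem:univ}(b), the map $x\mapsto M_1^{-d}x(T)$
is admissible. Now (\ref{eq:split}) gives
$$\|p(T)\|\leq\|p(0)\|+M_1^d\|x\|\leq3(2K_0)^dM^d\,\|p(C)\|$$
for every matrix-valued polynomial $p=p(0)+x$.
\end{gen}

\begin{gen}{\bf Proof of (c).}
We take $c=\frac12(5d\kappa)^{-d}$. If $M\leq5d\kappa$, the operator
$T=C$ will do. Otherwise write $M=5t_1$, where $t_1=d\kappa t$ and
$t>1$. Choose an integer $n\geq(mt^d)^d$, and let $R$ and $Q$ be as in
Proposition \ref{prop:matrices}. Define
$$\psi(x)=(\pi_nx)(tR)\qquad(x\in\X).$$

Let $x$ be an $m\times m$ matrix over $\X$ and put $f=\pi_nx$. By
(\ref{eq:proj}), $\|f\|_u\leq\|x\|$. Since $\|R_i\|\leq\kappa$, Lemma
\ref{lem:univ} gives $\|f_1(tR)\|\leq\kappa t\|x\|$. For $2\leq r\leq d$
we apply Proposition \ref{prop:matrices}(b) to each entry of $f_r$, and
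obtain
$$\|f_r(tR)\|\leq m\,t^d\kappa\,n^{-1/d}\|x\|\leq\kappa\|x\| .$$
Consequently
\begin{equation}\label{eq:small}
\|\psi(x)\|\leq t_1\|x\|\qquad(x\in M_m(\X)).
\end{equation}
In particular $\|\psi(z^k)\|\leq t_1w_k$, so (\ref{eq:quad}) applies to
$\psi/t_1$.

Now let $x$ and $y$ be matrices of any size. By (\ref{eq:circ}) and
Proposition \ref{prop:matrices}(a), we have
$\psi(x\circ y)=\psi(x)\psi(y)$. Hence
\begin{equation}\label{eq:near}
\|\psi(xy)-\psi(x)\psi(y)\|\leq2s\,t_1\|x\|\,\|y\| .
\end{equation}
We define a second operator space structure on $\X$ by
$$|x|=\max\{\,t_1\|x\|,\ \|\psi(x)\|\,\}.$$
Since $t_1\geq1$ and $1+2s\leq K_0$, the estimates (\ref{eq:mult}) and
(\ref{eq:near}) give $|xy|\leq K_0|x|\,|y|$. A second use of Blecher's
theorem produces an operator $T$ such that
$$K_0|x|\leq\|x(T)\|\leq2K_0|x|$$
for all matrices $x$ over $\X$.

If $p=p(0)+x$ has size $m$, then $|x|=t_1\|x\|$ by (\ref{eq:small}).
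Using (\ref{eq:split}), we find
$$\|p(T)\|\leq\|p(0)\|+2K_0t_1\|x\|\leq(1+4t_1)\|p(C)\|\leq M\|p(C)\| .$$
On the other hand, the matrix $x=j_nQ$ satisfies $\|x\|\leq1$ and
$\psi(x)=t^dQ(R)$. Thus $\|x(C)\|\leq2K_0$, while
$\|x(T)\|\geq K_0t^d$. We conclude that $M_{cd}(T,C)\geq t^d/2=cM^d$.
\myqed
\end{gen}

\section{Several applications}

\noi {\bf Factorization of matrices.} Theorem \ref{thm:pisier} turns our
results into statements in which homomorphisms do not appear.

\begin{cor}\label{cor:length}
Let $d\geq2$. Let $\A$ be the algebra $\A(C)$ of Theorem \ref{thm:main},
or one of the algebras of Theorem \ref{thm:tensor}. Then the
factorization {\rm(\ref{eq:length})} holds for $\ell=d$ with some
constant $K$. It fails for $\ell=d-1$ with every constant.
\end{cor}

\noi {\bf Prescribed growth of the powers.} Sz.-Nagy's original question
was whether the constant in $\|T^k\|\leq M$ can be removed by a
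similarity. For suitable majorants of polynomial growth the answer is
positive, and the cost can be any integral power of $M$.

\begin{cor}\label{cor:powers}
Let $d\geq1$ and $a>1/2$. There are constants $c,K>0$ and a sequence
$1\leq\omega_k\leq Kk^a$ such that the following holds for all $M\geq1$.
If $\|T^k\|\leq M\omega_k$ for all $k\geq1$, then there is an invertible
$L$ with $\|L\|\,\|L^{-1}\|\leq KM^d$ and
\begin{equation}\label{eq:powers}
\|L^{-1}T^kL\|\leq\omega_k\qquad(k\geq1).
\end{equation}
For some such $T$, every $L$ satisfying {\rm(\ref{eq:powers})} has
$\|L\|\,\|L^{-1}\|\geq cM^d/K$.
\end{cor}

\noindent {\bf Proof.} Take $\omega_k=\|C^k\|$. The first assertion
follows from Theorem \ref{thm:main}(b) and (\ref{eq:paulsen}). Let $T$
be given by Theorem \ref{thm:main}(c), and let $L$ satisfy
(\ref{eq:powers}). Part (b), with bound $1$, gives
$M_{cd}(L^{-1}TL,C)\leq K$. Hence
$cM^d\leq M_{cd}(T,C)\leq K\|L\|\,\|L^{-1}\|$. \myqed

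\begin{rmk}
The operator $T$ in the last proof is polynomially dominated by $C$ with
bound $M$. So the degree of $\A(C)$ is still $d$ if it is defined
through similarity to contractive homomorphisms instead of completely
contractive ones. Both definitions occur in \cite{pisier:degree}.
Moreover, the constant in Theorem \ref{thm:main}(c) does not depend on
$m$. Assuming (\ref{eq:dom}) for matrices of a fixed size therefore does
not lower the exponent.
\end{rmk}

\section{Proof of Proposition \ref{prop:matrices}}

We label the $dn$ variables as $\zeta_{k,i}$, with $1\leq k\leq d$ and
$1\leq i\leq n$. For $\mathbf{i}=(i_1,\ldots,i_d)\in\{1,\ldots,n\}^d$ we
put $\zeta_{\mathbf{i}}=\zeta_{1,i_1}\cdots\zeta_{d,i_d}$. These are
$n^d$ distinct monomials.

Let $\Hh_r$ be the Hilbert space of scalar homogeneous polynomials of
degree $r$, with the norm $\|\cdot\|_2$. A monomial of degree at most
$d$ has at most $2^d$ divisors. Hence, by the Cauchy-Schwarz inequality,
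\begin{equation}\label{eq:l2}
\|gf\|_2\leq2^{d/2}\|g\|_2\|f\|_2\qquad(g\in\Hh_r,\ f\in\Hh_j,\ r+j\leq d).
\end{equation}

\begin{gen}{\bf The polynomial $Q$.}
Let $U_1,\ldots,U_n$ be unitary matrices of size $\nu$ satisfying
(\ref{eq:free}). Let $F$ be the unitary Fourier matrix of size $n$,
whose entries all have modulus $n^{-1/2}$. On $H=\C^n\otimes\C^{\nu}$
set
$$U=\sum_ie_{ii}\otimes U_i,\qquad
D_k=\sum_i\zeta_{k,i}\,e_{ii}\otimes I,$$
and
$$Q=UD_1\,(F\otimes I)UD_2\,\cdots\,(F\otimes I)UD_d
=\sum_{\mathbf{i}}a_{\mathbf{i}}\,\zeta_{\mathbf{i}} .$$
This polynomial has the form required in (c). Its coefficients are
$$a_{\mathbf{i}}=n^{-(d-1)/2}\chi_{\mathbf{i}}\;e_{i_1i_d}\otimes
U_{i_1}\cdots U_{i_d},\qquad|\chi_{\mathbf{i}}|=1 .$$
We apply (\ref{eq:free}) to each of the $n^2$ blocks of
$\sum\alpha_{\mathbf{i}}a_{\mathbf{i}}$ and add the squares of the
resulting bounds. This gives
\begin{equation}\label{eq:scalar}
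\Big\|\sum\alpha_{\mathbf{i}}a_{\mathbf{i}}\Big\|\leq
2(d+1)\,n^{-(d-1)/2}\Big(\sum|\alpha_{\mathbf{i}}|^2\Big)^{1/2}.
\end{equation}

Let $\overline{a}_{\mathbf{i}}$ be the complex conjugate matrix. Consider
the unit vector $\Omega=(n\nu)^{-1/2}\sum e_j\otimes e_j$, where $(e_j)$
is the standard basis of $H$. Then
\begin{equation}\label{eq:trace}
\Big\|\sum a_{\mathbf{i}}\otimes\overline{a}_{\mathbf{i}}\Big\|\geq
\sum\langle(a_{\mathbf{i}}\otimes\overline{a}_{\mathbf{i}})\Omega,\Omega\rangle
=\frac1{n\nu}\sum\operatorname{Tr}(a_{\mathbf{i}}a_{\mathbf{i}}^{\ast})
=\frac{n^d\,n^{-(d-1)}\,\nu}{n\nu}=1 .
\end{equation}

Define a linear map $\varphi:\Hh_d\to\B(H)$ by
$\varphi(\zeta_{\mathbf{i}})=\overline{a}_{\mathbf{i}}$, and $\varphi=0$
on the other monomials. By (\ref{eq:scalar}),
\begin{equation}\label{eq:phi}
\|\varphi(f)\|\leq2(d+1)\,n^{-(d-1)/2}\|f\|_2 .
\end{equation}
We are going to construct $R$ so that $f(R)$ is a copy of $\varphi(f)$
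for every $f\in\Hh_d$.
\end{gen}

\begin{gen}{\bf Two Hilbertian seminorms.}
For $0\leq j\leq d$ let $H_j=\Hh_j\otimes H$, with its Hilbert space
norm. Define $\Gamma:H_d\to H$ by $\Gamma(f\otimes h)=\varphi(f)h$. Let
$\Delta_j$ be the positive semidefinite operator on $H_j$ such that
$$\|\Delta_j\xi\|^2=\sum_{|J|=d-j}\|\Gamma(\zeta^J\xi)\|^2 .$$

Let $r\geq1$ and $j+r\leq d$. Take $g\in\Hh_r$ with $\|g\|_2=1$, and let
$X:H_j\to H_{j+r}$ be the multiplication by $g$. With
$\delta=n^{-(r-1)/2}$, we claim that
\begin{equation}\label{eq:three}
\|X\|\leq\kappa,\qquad
\|\Delta_{j+r}X\xi\|\leq\kappa\|\Delta_j\xi\|,\qquad
\|\Delta_{j+r}X\|\leq\kappa\delta .
\end{equation}

The first estimate follows from (\ref{eq:l2}). For the second, note that
$\|\Delta_j\xi\|$ is the Hilbert-Schmidt norm of the map
$f\mapsto\Gamma(f\xi)$ on $\Hh_{d-j}$. Replacing $\xi$ by $g\xi$
composes this map with the multiplication by $g$ from $\Hh_{d-j-r}$ to
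$\Hh_{d-j}$, and (\ref{eq:l2}) applies again.

For the third, write $\xi=\sum_{|I|=j}\zeta^I\otimes h_I$. This sum has
at most $(dn)^j$ terms, and $\|\zeta^{I+J}g\|_2=1$. For $|J|=d-j-r$,
(\ref{eq:phi}) gives
$$\|\Gamma(\zeta^Jg\xi)\|\leq\sum_I\|\varphi(\zeta^{I+J}g)\|\,\|h_I\|
\leq2(d+1)\,n^{-(d-1)/2}(dn)^{j/2}\|\xi\| .$$
There are at most $(dn)^{d-j-r}$ such $J$. Therefore
$$\|\Delta_{j+r}X\xi\|\leq2(d+1)\,n^{-(d-1)/2}(dn)^{(d-r)/2}\|\xi\|
\leq\kappa\delta\|\xi\| .$$
\end{gen}

\begin{gen}{\bf Interpolation.}
The small factor $\delta$ in (\ref{eq:three}) appears only when we pass
from the first seminorm to the second. In order to gain at every level,
we make this passage gradually. We put
$$|\xi|_j=\|\Delta_j^{\,j/d}\xi\|\qquad(\xi\in H_j).$$

Apply (\ref{eq:heinz}) with $Y=\Delta_{j+r}X$, $A=\Delta_j$, $B=I$ and
$\theta=j/(j+r)$. The last two estimates in (\ref{eq:three}) give
$$\|\Delta_{j+r}X\xi\|\leq\kappa\,\delta^{\,r/(j+r)}
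\|\Delta_j^{\,j/(j+r)}\xi\| .$$
Now apply (\ref{eq:heinz}) with $Y=X$, $A=\Delta_j^{\,j/(j+r)}$,
$B=\Delta_{j+r}$ and $\theta=(j+r)/d$. We obtain
\begin{equation}\label{eq:interp}
|g\xi|_{j+r}\leq\kappa\,\delta^{\,r/d}|\xi|_j
=\kappa\,n^{-r(r-1)/(2d)}|\xi|_j .
\end{equation}
\end{gen}

\begin{gen}{\bf The operators $R_i$.}
Let $\widetilde{H}_j$ be the Hilbert space obtained from
$(H_j,|\cdot|_j)$ by factoring out the null vectors. By
(\ref{eq:interp}), the multiplication by the $i$th variable induces a
map $\widetilde{H}_j\to\widetilde{H}_{j+1}$ for $j<d$. Let $R_i$ be the
operator on $\widetilde{H}_0\oplus\cdots\oplus\widetilde{H}_d$ which is
given by these maps and vanishes on $\widetilde{H}_d$.

The $R_i$ commute and satisfy (a). If $g$ is homogeneous, then $g(R)$
sends different summands into different summands. Hence (b) follows from
(\ref{eq:interp}).

Finally, $\widetilde{H}_0=H$, and $\Gamma$ identifies $\widetilde{H}_d$
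isometrically with a subspace of $H$. With these identifications, the
restriction of $f(R)$ to $\widetilde{H}_0$ is $\varphi(f)$ for every
$f\in\Hh_d$. Thus
$\|Q(R)\|=\|\sum a_{\mathbf{i}}\otimes\overline{a}_{\mathbf{i}}\|\geq1$
by (\ref{eq:trace}). \myqed
\end{gen}

\section{Remaining proofs}

\noi {\bf Proof of Proposition \ref{prop:weights}.} We start from the
weight $k^a$ and lower it on short intervals which begin at the points
$\mu_n(I)$.

Put $P_n=(d+1)^{dn}$. The additive map
$\lambda_n(I)=\sum_iI_i(d+1)^{i-1}$ sends $\I_n$ injectively into
$[1,P_n-1]$. We choose positive integers $L_n$ and $G_n$ by induction.
First take $L_n$ so large that
\begin{equation}\label{eq:L}
P_n\sum_{j\geq0}(L_n+j)^{-2a}\leq2^{-n}
\end{equation}
and, if $n\geq2$, $L_n\geq P_{n-1}G_{n-1}$. Then set
$$b_n=(P_n^2L_n)^d,\qquad q_n=b_n^2,\qquad G_n=b_n^{2d+1},\qquad
\mu_n=G_n\lambda_n .$$
When $n$ is fixed we omit it from the notation. We have
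\begin{equation}\label{eq:param}
q\geq4P,\qquad G\geq2L,\qquad(P^2Lq)^d=G,\qquad q^{d+1}\geq PG .
\end{equation}
The intervals $[\mu_n(I),\mu_n(I)+G_n)$, $I\in\I_n$, are disjoint and
lie in $[G_n,P_nG_n)$. The latter intervals are disjoint for different
$n$. This proves (a).

If $k=\mu(I)+j$ with $I\in\I_n$ and $0\leq j<G$, put
$$h_k=\min\{\,k,\ q^{|I|}(L+j)\,\}.$$
For all other $k\geq1$ put $h_k=k$. We say that $k$ is \emph{low} (at
stage $n$) if $h_k<k$. In that case $qj<k<PG$, and so $j<G/4$.

Put $g_k=(P^2Lq)^{|I|}$ if $k=\mu(I)$ with $I\in\I_n$, and $g_k=h_k$
otherwise. By (\ref{eq:param}), $1\leq h_k\leq g_k\leq k$ for all $k$.
We define
$$v_k=h_k^a,\qquad w_k=g_k^a,\qquad W_n=(P_n^2L_nq_n)^a .$$
At each of the at most $P$ points $k=\mu(I)$ we have
$v_k/w_k\leq P^{-2a}\leq1/P$. This proves (b).

Let $\delta_k=2/(L+j)$ if $k=\mu(I)+j$ is low, and $\delta_k=2/k$
otherwise. Then $\delta_kh_k\geq2$ for all $k$, and
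$\delta_kh_k\geq2q$ for low $k$. By (\ref{eq:L}), the sequence
$\eps_k=(2\delta_k)^a$ is square summable. Since
$(\delta_k+\delta_l)^a\leq\eps_k+\eps_l$, it is enough for (c) to prove
that
\begin{equation}\label{eq:goal}
g_{k+l}\leq(\delta_k+\delta_l)h_kh_l
\end{equation}
for each non-resonant pair with $k\geq l$.

If $k$ is not low, then $g_{k+l}\leq2k\leq\delta_lh_lh_k$. Suppose now
that $k=\mu(I)+j$ is low at stage $n$. Then $g_{k+l}\leq k+l<2PG$. There
are three cases.

\noi \emph{Case 1: $l<G/2$.} Then $0<j+l<G$, so that
$$g_{k+l}=h_{k+l}\leq q^{|I|}(L+j+l)=h_k\Big(1+\frac{l}{L+j}\Big).$$
If $l$ is low, it belongs to an earlier stage. Hence $l\leq L$, and the
right hand side is at most $2h_k\leq\delta_lh_lh_k$. If $l$ is not low,
the right hand side equals $\frac12(\delta_k+\delta_l)h_kh_l$.

\noi \emph{Case 2: $l\geq G/2$ and $l$ is not low.} Then
$g_{k+l}\leq4Pl\leq2ql\leq\delta_kh_kh_l$.

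\noi \emph{Case 3: $l\geq G/2$ and $l$ is low.} Since $L\leq l\leq k$,
the integer $l$ is low at the same stage $n$, say $l=\mu(J)+j'$. With
$r=|I|+|J|$ we have
$$(\delta_k+\delta_l)h_kh_l=2q^r(2L+j+j').$$
If $r>d$, this is at least $2q^{d+1}\geq2PG\geq g_{k+l}$. If $r\leq d$,
then $j+j'>0$ because the pair is not resonant. We also have $j+j'<G$
and $k+l=\mu(I+J)+j+j'$. Hence $g_{k+l}=h_{k+l}\leq q^r(L+j+j')$.

\smallskip
Thus (\ref{eq:goal}) holds in all cases. \myqed

\noi {\bf Proof of Theorem \ref{thm:tensor}.} Let $u$ be a unital
homomorphism on $\A$ with $\|u\|\leq M$. Let $x=x_0+\cdots+x_d$ be a
matrix over the algebraic tensor or symmetric algebra, decomposed
according to the degree. For $|\lambda|=1$, the map
$x\mapsto\sum_r(M\lambda)^{-r}u(x_r)$ is a unital homomorphism which is
contractive on $E$. Hence the polynomial
$\lambda\mapsto\sum_r\lambda^{d-r}M^{-r}u(x_r)$ is bounded by $\|x\|$ on
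the unit circle. Evaluating it at $\lambda=1/M$ gives
$\|u\|_{cb}\leq M^d$.

For the lower estimate, let $t>1$ and choose an integer $n\geq t^{d^2}$.
Let $R$ and $Q$ be as in Proposition \ref{prop:matrices}, and keep the
notation $\Hh_r$ of Section 6. By Dvoretzky's theorem \cite{dvoretzky},
there is $J:\ell_2^{dn}\to E^{\ast}$ with
$2\|\alpha\|\leq\|J\alpha\|\leq3\|\alpha\|$ for all $\alpha$. It is the
adjoint of a map $\Theta:E\to\Hh_1$ of norm at most $3$. The image under
$\Theta$ of the unit ball contains the open ball of radius $2$. So there
are $y_i\in E$ with $\|y_i\|\leq1$ and $\Theta y_i=\zeta_i$ for
$1\leq i\leq dn$.

Extend $\Theta$ to a unital homomorphism from the algebraic tensor or
symmetric algebra into the truncated polynomial algebra
$\Hh=\Hh_0\oplus\cdots\oplus\Hh_d$. Put $\gamma=3\cdot2^{d/2}$. By
(\ref{eq:l2}), for $y\in E$ the multiplication by $\gamma^{-1}\Theta y$
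has norm at most $\|y\|$ on the Hilbert space $\Hh$. It therefore
defines a contractive representation of $\A$. Applying this
representation to the vector $1$, we find
$$\|(\Theta x)_r\|_2\leq\gamma^r\|x\|\qquad(0\leq r\leq d).$$

By Proposition \ref{prop:matrices}(a), the formula
$u(x)=(\Theta x)(tR)$ defines a unital homomorphism. By (b) and the
choice of $n$,
$$\|u\|\leq1+\sum_{r=1}^{d}\kappa\,\gamma^rt^rn^{-r(r-1)/(2d)}
\leq2d\kappa\gamma^d\,t .$$
Let $x$ be the matrix over $\A$ obtained by replacing each $\zeta_i$ by
$y_i$ in the product $A_1D_1\cdots A_dD_d$. Then $\|x\|\leq1$ and
$u(x)=t^dQ(R)$, so that $\|u\|_{cb}\geq t^d$. Since also
$\Phi_{\A}\geq1$, the theorem holds with $c=(2d\kappa\gamma^d)^{-d}$.
\myqed

\begin{thebibliography}{99}

\bibitem{badea} C. Badea, \emph{Operators near completely polynomially
dominated ones and similarity problems}, J. Operator Theory {\bf 49}
(2003), 3--23.

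\bibitem{blecher} D. P. Blecher, \emph{A completely bounded
characterization of operator algebras}, Math. Ann. {\bf 303} (1995),
227--239.

\bibitem{blm} D. P. Blecher and C. Le Merdy, \emph{Operator algebras and
their modules: an operator space approach}, Oxford University Press,
2004.

\bibitem{blecher/paulsen} D. P. Blecher and V. I. Paulsen,
\emph{Explicit construction of universal operator algebras and
applications to polynomial factorization}, Proc. Amer. Math. Soc.
{\bf 112} (1991), 839--850.

\bibitem{christensen} E. Christensen, \emph{Finite von Neumann algebra
factors with property $\Gamma$}, J. Funct. Anal. {\bf 186} (2001),
366--380.

\bibitem{dvoretzky} A. Dvoretzky, \emph{Some results on convex bodies
and Banach spaces}, Proc. Internat. Sympos. Linear Spaces (Jerusalem,
1960), 1961, 123--160.

\bibitem{foguel} S. R. Foguel, \emph{A counterexample to a problem of
Sz.-Nagy}, Proc. Amer. Math. Soc. {\bf 15} (1964), 788--790.

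\bibitem{haagerup:map} U. Haagerup, \emph{An example of a non nuclear
C$^{\ast}$-algebra, which has the metric approximation property},
Invent. Math. {\bf 50} (1979), 279--293.

\bibitem{haagerup:cyclic} U. Haagerup, \emph{Solution of the similarity
problem for cyclic representations of C$^{\ast}$-algebras}, Ann. of
Math. {\bf 118} (1983), 215--240.

\bibitem{ht} U. Haagerup and S. Thorbj{\o}rnsen, \emph{A new application
of random matrices: ${\rm Ext}(C^{\ast}_{\rm red}(F_2))$ is not a
group}, Ann. of Math. {\bf 162} (2005), 711--775.

\bibitem{heinz} E. Heinz, \emph{Beitr\"age zur St\"orungstheorie der
Spektralzerlegung}, Math. Ann. {\bf 123} (1951), 415--438.

\bibitem{kalton/lemerdy} N. J. Kalton and C. Le Merdy, \emph{Solution of
a problem of Peller concerning similarity}, J. Operator Theory {\bf 47}
(2002), 379--387.

\bibitem{kato} T. Kato, \emph{Notes on some inequalities for linear
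operators}, Math. Ann. {\bf 125} (1952), 208--212.

\bibitem{lss} H. H. Lee, E. Samei and N. Spronk, \emph{Some weighted
group algebras are operator algebras}, Proc. Edinb. Math. Soc. {\bf 58}
(2015), 499--519.

\bibitem{openai} OpenAI, \emph{Kadison's similarity theorem through
uniform derivation estimates}, preprint, 2026,
\texttt{github.com/openai/math}.

\bibitem{paulsen:pams} V. I. Paulsen, \emph{Completely bounded
homomorphisms of operator algebras}, Proc. Amer. Math. Soc. {\bf 92}
(1984), 225--228.

\bibitem{paulsen:book} V. I. Paulsen, \emph{Completely bounded maps and
operator algebras}, Cambridge University Press, 2002.

\bibitem{pisier:jams} G. Pisier, \emph{A polynomially bounded operator
on Hilbert space which is not similar to a contraction}, J. Amer. Math.
Soc. {\bf 10} (1997), 351--369.

\bibitem{pisier:degree} G. Pisier, \emph{The similarity degree of an
operator algebra}, St. Petersburg Math. J. {\bf 10} (1999), 103--146.

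\bibitem{pisier:length} G. Pisier, \emph{Similarity problems and
length}, Taiwanese J. Math. {\bf 5} (2001), 1--17.

\bibitem{pisier:mult} G. Pisier, \emph{Multipliers of the Hardy space
$H^1$ and power bounded operators}, Colloq. Math. {\bf 88} (2001),
57--73.

\bibitem{pisier:groups} G. Pisier, \emph{Are unitarizable groups
amenable?}, in Infinite groups: geometric, combinatorial and dynamical
aspects, Progr. Math. {\bf 248}, Birkh\"auser, 2005, 323--362.

\bibitem{pisier:nuclear} G. Pisier, \emph{A similarity degree
characterization of nuclear C$^{\ast}$-algebras}, Publ. Res. Inst. Math.
Sci. {\bf 42} (2006), 691--704.

\bibitem{ricard} \'E. Ricard, \emph{On a question of Davidson and
Paulsen}, J. Funct. Anal. {\bf 192} (2002), 283--294.

\bibitem{varo:Q} N. Th. Varopoulos, \emph{Some remarks on $Q$-algebras},
Ann. Inst. Fourier {\bf 22} (1972), no.~4, 1--11.

\bibitem{varo:vn} N. Th. Varopoulos, \emph{On an inequality of von
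Neumann and an application of the metric theory of tensor products to
operators theory}, J. Funct. Anal. {\bf 16} (1974), 83--100.

\end{thebibliography}

\end{document}
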